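# Foulkes' conjecture in a nearly linear range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foulkes conjectured in 1950 that $S^a(S^bV)$ embeds in $S^b(S^aV)$ whenever $b\ge a$. We prove this for $b\ge Ca\log^2a$, where $C$ is an absolute constant. For $b\ge Ca$ we prove the conjectured inequality of multiplicities for all partitions outside an explicit narrow window. For all $b\ge a$ we prove it for partitions with at most $b-a+2$ boxes below the second row.

## 1. Introduction

We work over $\mathbb C$. Let $m_{k,d}(\lambda)$ be the multiplicity of the irreducible $GL(V)$-module $S_\lambda V$ in $S^k(S^dV)$. Foulkes' conjecture [F] states that

$$m_{a,b}(\lambda)\le m_{b,a}(\lambda)\qquad(a\le b,\ \lambda\vdash ab).\tag{$*$}$$

It is the problem behind Paget and Wildon's work [PW], which uses set families to find the minimal constituents of these modules.

**Previous results.** The conjecture is known for $a=2$ [T], $a=3$ [DS], $a=4$ [MN, M] and $a=5$ [CIM]. It also holds in the stable range, where $\lambda$ has few boxes below the first row [BP, S]. Brion [B1] proved it for $b$ sufficiently large in terms of $a$. His effective bound [B2] is exponential in $a$ when $\dim V=a$.

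The strongest general bound I know of is $b\ge a(a-1)$, announced by OpenAI in 2026 together with the case $a=6$ [O]. I cite this from memory and have not checked the source, so a proof of that bound is included as Lemma 4. Both general bounds come from the canonical Foulkes–Howe map, which is not always injective [MN].

**New results.** Throughout, $a\ge2$ and

$$w=\lambda_2+\lambda_3+\cdots,\qquad z=\lambda_3+\lambda_4+\cdots.$$

**Theorem 1.** There is an absolute constant $C$ such that, if $b\ge Ca\log^2a$, then $S^a(S^bV)$ embeds in $S^b(S^aV)$ for every $V$.

**Theorem 2.** There is an absolute constant $C$ such that, if $b\ge Ca$, then $(*)$ holds for every $\lambda$ except possibly those satisfying both

$$\frac b2\le z\le Ca\log^2a\qquad\text{and}\qquad\frac{a^2}{C\log^2a}\le\lambda_2\le\frac{Ca^3}{z}.$$

**Theorem 3.** If $a\le b$ and $z\le b-a+2$, the Foulkes–Howe map is injective on the $\lambda$-isotypic component. In particular $(*)$ holds.

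Theorem 2 implies Theorem 1, because the window is empty when $b>2Ca\log^2a$. The constants are effective but very large. The full conjecture is not proved here.

The proof uses the canonical map only for nearly two-row shapes, and compares multiplicities directly for all others. For most shapes we build highest weight vectors from set families, in the spirit of [PW] and [BIP]. The families are chosen to detect every permutation of a configuration of vectors, which gives lower bounds for multiplicities as well as nonvanishing.

## 2. Notation and reduction

Since $m_{a,b}(\lambda)=0$ if $\lambda$ has more than $a$ rows, assume it has at most $a$ rows. We take $\dim V$ as large as needed. Write $[M:\lambda]$ for a multiplicity, $K_{\lambda\alpha}$ for a Kostka number, and $d_N(\lambda)=\dim S_\lambda\mathbb C^N$. The columns of $\mu+\nu$ are those of $\mu$ together with those of $\nu$, and $d_N(\mu+\nu)\le d_N(\mu)d_N(\nu)$.

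A *bracket* of length $\ell$ is the determinant of the first $\ell$ coordinates of $\ell$ of the vectors $y_1,\dots,y_N\in V^*$. Let $R(\mu,\alpha)$ be the span of the products of brackets, one for each column of $\mu$, that have degree $\alpha_i$ in $y_i$. We use four known facts.

**(F1)** $R(\mu,\alpha)$ is the space of highest weight vectors of weight $\mu$ in $\bigotimes_iS^{\alpha_i}V$, and has dimension $K_{\mu\alpha}$. Hence $m_{N,a}(\mu)=\dim R(\mu,(a^N))^{\mathfrak S_N}$, and $m_{a,b}(\lambda)\le d_a(\lambda)$.

**(F2)** If $m_{l,a}(\nu)>0$, then $m_{k+l,a}(\mu+\nu)\ge m_{k,a}(\mu)$, because $\operatorname{Sym}(S^aV)$ is a domain.

**(F3)** If $\alpha$ dominates $\beta$, then $K_{\mu\alpha}\le K_{\mu\beta}$. This applies when $|\alpha|=|\beta|$, $\alpha$ has at most $j$ parts, and every part of $\beta$ is at most $|\alpha|/j$.

**(F4)** If $k,a\ge8$ and $\tau=(\tau_1,\tau_2)\vdash ka$ has $\tau_2\ne1$, then $m_{k,a}(\tau)>0$. This is the strict unimodality of Gaussian coefficients [PP].

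In Sections 4–6 we assume that **$a$ exceeds a large absolute constant and $120a\le b\le a^2$**. Put $D=\lfloor a/(100\log a)\rfloor$. Under these assumptions we prove three propositions, in which $C_1$ is an absolute constant.

**Proposition A.** $(*)$ holds if $\lambda_3\ge2$ and $w\le D^2/30$.

**Proposition B.** $(*)$ holds if $b/2\le z\le a^{1.95}$, $\lambda_2\ge a^{1.96}$ and $\lambda_2z\ge C_1a^3$.

**Proposition C.** $(*)$ holds if $z\ge a^{1.95}$.

*Proof of Theorem 2.* Lemma 4 below covers $b\ge a(a-1)$. So, after enlarging $C$, we may make the assumptions above. Suppose $(*)$ fails for $\lambda$.

Theorem 3 gives $z\ge b/2>a$, so $\lambda_3\ge2$. Propositions A and C give $z<a^{1.95}$ and

$$\lambda_2=w-z\ge D^2/60\ge a^{1.96}.$$

Proposition B then gives $\lambda_2z<C_1a^3$, whence $z=O(a\log^2a)$. ∎

## 3. The canonical map

Call a form *split* if it is a product of linear forms. The Foulkes–Howe map $S^a(S^bV)^*\to S^b(S^aV)^*$ sends a homogeneous polynomial $P$ of degree $a$ on $S^bV$ to $P(y_1\cdots y_b)$. In this section the $y_i$ lie in $V$. The kernel $\mathcal K$ consists of the polynomials that vanish on split forms.

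**Lemma 4** ([O]). If $b\ge a(a-1)$, then $\mathcal K=0$.

*Proof.* By $\mathfrak{sl}_2$-theory, the polarization $y\cdot\partial_x$ is injective on bihomogeneous polynomials with $\deg_x>\deg_y$. We induct on $a$, starting from $a=1$, where the claim is that split forms span.

Let $T$ be the symmetric multilinear form of $P\in\mathcal K$. Put $n=a-1$ and $Q=y_1\cdots y_{b-n}$. Since $(t^n+\varepsilon x^n)Q$ splits,

$$T(x^nQ,t^nQ,\dots,t^nQ)=0.$$

Up to a nonzero scalar, the left side arises from $T(x^b,t^nQ,\dots,t^nQ)$ by applying each $y_j\cdot\partial_x$ once. Each step is injective, so this polynomial also vanishes. By induction,

$$T(x^b,t^nx_2^{b-n},\dots,t^nx_a^{b-n})=0.$$

This arises from $T(x^b,x_2^b,\dots,x_a^b)$ by applying each $t\cdot\partial_{x_i}$ exactly $n$ times. Before each step, $\deg_{x_i}>b-n\ge n^2>\deg_t$. Hence $T=0$. ∎

We need the following theorem of Aprodu, Farkas, Papadima, Raicu and Weyman [A, Theorem 1.5].

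> Let $\dim E=n+1\ge3$. Let $F\subset\bigwedge^2E$ have dimension $2n-1$, and suppose $F^\perp$ contains no nonzero decomposable vector. Then the Koszul differential $F\otimes S^qE\to E\otimes S^{q+1}E$ is injective for $q=n-2$.

Multiplying by a linear form shows that it is also injective for all smaller $q$.

**Lemma 5.** Let $\dim L=2$ and $n\ge a$. If a homogeneous polynomial $P$ of degree $a$ on $S^n(L\oplus\mathbb Cv)$ vanishes on split forms, then $dP_g(v^2h)=0$ for all $g\in S^nL$ and $h\in S^{n-2}L$.

*Proof.* Write a form as $g+vg_1+v^2g_2+\cdots$. The part of $P$ of weight two under scaling $v$ also vanishes on split forms. It equals $\alpha_g(g_1,g_1)+\beta_g(g_2)$, where $\beta_g$ is linear and $\alpha_g$ is a symmetric bilinear form of degree $a-2$ in $g$. We must show that $\beta=0$.

Let $g=\ell_1\cdots\ell_n$ have distinct roots. The forms $h_i=g/\ell_i$ are a basis of $S^{n-1}L$. Evaluating at $\prod_i(\ell_i+c_iv)$ gives

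$$\alpha_g(h_i,h_i)=0,\qquad 2\alpha_g(h_i,h_j)=-\beta_g(h_ih_j/g)\quad(i\ne j).$$

Now $S^{2n-2}L=\langle h_1^2,\dots,h_n^2\rangle\oplus gS^{n-2}L$. Define a functional $\kappa_g$ on this space by $\kappa_g(h_i^2)=0$ and $\kappa_g(gh)=-\beta_g(h)/2$. Then $\alpha_g(p,p')=\kappa_g(pp')$, so $\kappa_g$ is polynomial of degree $a-2$ in $g$.

Let $J:\bigwedge^2S^nL\to S^{2n-2}L$ be the Jacobian. It is surjective and kills no nonzero decomposable vector. The forms $\ell h_i$ with $\ell\in L$ span $S^nL$, and $J(g,\ell h_i)$ is a multiple of $h_i^2$. Hence $\kappa_g(J(g,p))=0$ for all $g,p\in S^nL$.

With $E=(S^nL)^*$ and $F=\operatorname{im}J^*$, this says that $\kappa\in F\otimes S^{a-2}E$ is killed by the Koszul differential. Thus $\kappa=0$, and so $\beta=0$. ∎

*Proof of Theorem 3.* Write $V=L\oplus W$, with bases $x_1,x_2$ of $L$ and $x_3,x_4,\dots$ of $W$. Grade polynomials by scaling $W$, and call this degree the *order*. If $\lambda$ occurs in $\mathcal K$, then $\mathcal K$ has a nonzero element of order $z$. Let $k\le z$ be the least order with $\mathcal K_k\ne0$.

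For $\xi\in\operatorname{End}(S^bV)$ put $(D_\xi P)(f)=dP_f(\xi f)$. If $i\ge3$ and $j\le2$, then $D_{x_i\partial_j}$ preserves $\mathcal K$ and lowers the order, so it kills $\mathcal K_k$. Thus $\mathcal K_k$ is fixed by the unipotent group $\operatorname{Hom}(L,W)$.

We claim that, for $P\in\mathcal K_k$,

$$G:=dP_{y_1\cdots y_b}(x^2y_3\cdots y_b)=0\qquad\text{for all }x,y_i\in V.$$

At $f=y_1\cdots y_b$, the differential $dP_f$ kills each $V\cdot f/y_i$. So $G$ depends on $x$ only modulo $y_1,y_2$. The unipotent group moves a general pair $y_1,y_2$ to a basis of $L$. It therefore suffices to treat $y_1,y_2\in L$ and $x\in W$.

In that case $G$ has degree $k-2$ in the $W$-coordinates of $y_3,\dots,y_b$. If $G\ne0$, each of its monomials involves the $W$-coordinates of at most $k-2$ of these vectors. By symmetry, $G$ is nonzero at a point with $y_1,\dots,y_n\in L$, where $n=b-k+2\ge a$. This contradicts Lemma 5 for the polynomial $f'\mapsto P(f'y_{n+1}\cdots y_b)$, and proves the claim.

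By the claim, $D_\xi\mathcal K_k\subset\mathcal K$ for every operator $\xi=x_ix_j\partial_p\partial_q$. For a quadratic polynomial $\phi$, the operator $\xi_\phi:x^\alpha\mapsto\phi(\alpha)x^\alpha$ is a combination of these and of the $x_i\partial_i$. It also preserves the order, so $D_{\xi_\phi}$ preserves $\mathcal K_k$. Consequently the space

$$\mathfrak n=\{\xi:D_\xi\mathcal K_k=0\}$$

is stable under commutators with all $\xi_\phi$.

For $i\ge3$, $\mathfrak n$ contains $x_i\partial_1=\sum_\alpha\alpha_1E_{\alpha+e_i-e_1,\alpha}$, where the $E_{\beta,\alpha}$ are matrix units. The summands are simultaneous eigenvectors for these commutators. Their characters $\phi\mapsto\phi(\alpha+e_i-e_1)-\phi(\alpha)$ are distinct, so each summand lies in $\mathfrak n$.

Since $D_{E_{\beta,\alpha}}=f_\alpha\,\partial/\partial f_\beta$, a polynomial $P\in\mathcal K_k$ cannot involve the coefficient $f_\beta$ of any monomial containing a variable from $W$. So $P$ depends only on the component in $S^bL$. All binary forms split, so $P=0$, a contradiction. ∎

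## 4. Proof of Proposition A

Write $V=\mathbb Ct\oplus V'$ and $\gamma=(\lambda_2,\lambda_3,\dots)$. In this section multiplicities refer to $GL(V')$, and $S^i$ means $S^iV'$. If a partition $\nu$ has $n_i$ parts equal to $i$, put $H^\nu=\bigotimes_iS^{n_i}(S^i)$. Let

$$\mathcal P=\operatorname{Sym}(S^2\oplus\cdots\oplus S^a),$$

and let $\mathcal P_0$ be its subspace of polynomials of degree at most $b/3$.

**Step 1: $m_{b,a}(\lambda)\ge[\mathcal P_0:\gamma]$.**

We use a version of the classical protomorphs of binary forms. For $v\in V'$ put $q_j=t^{a-j}v^j\in S^aV$. For $2\le i\le a$, expand $(X-Y)^{i-1}(X-Z)$ and replace each $X^jY^kZ^l$ by $q_jq_kq_l$. This defines a $GL(V')$-equivariant map $\hat q_i:S^i\to S^3(S^aV)$.

The substitution $v\mapsto v+ct$ corresponds to translating $X,Y,Z$ by $c$, so it fixes $\hat q_i$. Also $\hat q_i(v^i)$ equals $q_0^2q_i$ plus a polynomial in the $q_j$ with $j<i$. Hence $q_0$ and the coordinates of all the $\hat q_i$ are algebraically independent.

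Padding with powers of $q_0$ therefore embeds $\mathcal P_0$ in $S^b(S^aV)$. Highest weight vectors of weight $\gamma$ go to highest weight vectors of weight $\lambda$.

**Step 2: an upper bound for $m_{a,b}(\lambda)$.**

Let $\mathcal T$ be the ring of symmetric polynomials in $y_1,\dots,y_a\in V'^*$, restricted to $\sum y_k=0$. Setting $t=1$ turns highest weight vectors of $S^a(S^bV)$ into translation-invariant symmetric polynomials. Thus $m_{a,b}(\lambda)\le[\mathcal T:\gamma]$.

Put $p(g)=\sum_kg(y_k)$, so that $p(V')=0$ in $\mathcal T$. By Möbius inversion, products of at most $a$ such power sums span $\mathcal T$. Its degree $w$ part is therefore spanned by images of the $H^\nu$, where $\nu\vdash w$ has at most $a$ parts, all at least $2$.

By Newton's identities, $p(v^i)$ is a polynomial of degree at most $i/2$ in $p(v^2),\dots,p(v^a)$. So $\mathcal T=\mathcal P/I$ for an ideal $I$.

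Call $\nu$ *bad* if its parts exceeding $a$ have sum greater than $b/3$. If $\nu$ is not bad, the image of $H^\nu$ lies in that of $\mathcal P_0$, because $a+b/6\le b/3$. Therefore

$$[\mathcal T:\gamma]\le[\mathcal P_0:\gamma]-[I\cap\mathcal P_0:\gamma]+\sum_{\nu\text{ bad}}[H^\nu:\gamma].\tag{1}$$

We show that the relations outweigh the bad terms.

**Step 3: relations.** Let $Q=S_{(a,2)}V'$. We claim that

$$[I\cap\mathcal P_0:\gamma]\ge\sum_\rho[Q\otimes H^\rho:\gamma],\tag{2}$$

where $\rho$ runs over partitions with at most $2a$ parts, all in $[2,a/3]$.

For $u,v\in V'$, the polynomial

$$\sum_kv(y_k)^2\prod_{l\ne k}(1-su(y_l))=\exp\Big(-\sum_{j\ge1}\frac{p(u^j)s^j}{j}\Big)\sum_{i\ge0}p(v^2u^i)s^i$$

has degree less than $a$ in $s$. The coefficient of $s^a$ on the right, with $p(V')=0$, gives an equivariant map $\Phi$ from $S^2\otimes S^a$ to the relations among power sums.

Restrict $\Phi$ to the summand $Q$. No term involves $S^{a+1}$, since that would need a factor of weight one. No term involves $S^{a+2}$, by Schur's lemma. So $\Phi(Q)\subset I$.

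Put $i=\lfloor a/2\rfloor$ and $j=a+2-i$. The component of $-\Phi$ in $S^i\otimes S^j$ is

$$v^2\otimes u^a\longmapsto\tfrac1j\,v^2u^{i-2}\otimes u^j+\tfrac1i\,u^i\otimes v^2u^{j-2}.$$

View tensors as polynomials in two vectors $X,Y$. Each term is a positive multiple of a power of $X\cdot\partial_Y$, followed in the second case by exchanging $X$ and $Y$. So each sends the highest weight vector $[XY]^2Y_1^{a-2}$ of $Q$ to a positive multiple of $[XY]^2X_1^{i-2}Y_1^{j-2}$. This component is therefore injective on $Q$.

Since $i,j>a/3$, extracting the terms that involve both $S^i$ and $S^j$ shows that multiplication $\bigoplus_\rho\Phi(Q)\otimes H^\rho\to I$ is injective. The products have degree at most $3a\le b/3$, which proves (2).

**Step 4: extracting $Q$ from a bad term.**

Let $\nu$ be bad. Realize $H^\nu$ in $V'^{\otimes w}$, with one block of tensor positions for each part. Let $J$ run over the sets of at most five blocks that contain a fixed largest block. There are at most $a^4$ such sets. Let $Y_J$ be the sum of the non-hook constituents of $\bigotimes_{k\in J}S^{\nu_k}$. Then

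$$[H^\nu:\gamma]\le\sum_J[Y_J\otimes H^{\nu\setminus J}:\gamma].\tag{3}$$

Indeed, $\gamma\supseteq(2,2)$. By the branching rule, a nonzero $\gamma$-isotypic tensor has a nonzero $(2,2)$-component for the symmetric group on some four positions. Choose $J$ to cover these positions. Hook Specht modules restrict to sums of hooks, so by Schur–Weyl duality the projection to $Y_J\otimes H^{\nu\setminus J}$ is nonzero. The projections are thus jointly injective, proving (3).

Counting semistandard tableaux with entries at most five, $Y_J$ has at most $(w+1)^{15}\le a^{30}$ constituents. Each has at most five rows and contains $(a,2)$, because $\nu_1>a$. By Pieri's rule, each embeds in some $Q\otimes S^{c_1}\otimes\cdots\otimes S^{c_5}$.

Let $\pi$ consist of the parts of $\nu\setminus J$ that are at most $a/3$, and put

$$M=w-a-2-|\pi|\ \ge\ b/3-a-2\ \ge\ 34a.$$

The $c_i$ and the other parts of $\nu\setminus J$ have sum $M$, and there are at most $5+3M/a\le4M/a$ of them. By (F3), replacing them by any partition of $M$ with parts at most $a/4$ can only increase multiplicities.

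Put $k=\lfloor M/(3D)\rfloor$. Let $\Omega_\pi$ be the set of partitions of $M$ into $k$ distinct parts in $[D,5D]$, none of which is a part of $\pi$. For $\beta\in\Omega_\pi$ we have $H^\pi\otimes\bigotimes_iS^{\beta_i}=H^{\pi\cup\beta}$.

Given $\pi$, the partition $\nu$ has at most $4M/a$ further parts, each less than $a^2$. So there are at most $a^{8M/a}$ choices for $\nu$. Since $a^{8M/a+34}\le a^{9M/a}$, we obtain

$$\sum_{\nu\text{ bad}}[H^\nu:\gamma]\le\sum_\pi a^{9M/a}\min_{\beta\in\Omega_\pi}[Q\otimes H^{\pi\cup\beta}:\gamma].\tag{4}$$

**Step 5: averaging.**

We have $3D\le M/k\le4D$. Build an element of $\Omega_\pi$ by choosing, for $i=1,\dots,k-1$, its $i$th partial sum within $D/2$ of $iM/k$. All parts then lie in $[2D,5D]$.

Each step has at least $D$ candidates, and at most $w/D\le D/30$ of the relevant sizes are already in use. So at least $D/2$ choices remain, even at the last step, which fixes two parts. Hence

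$$|\Omega_\pi|\ge(D/2)^{k-1}/k!.$$

Bound each minimum in (4) by the average over $\Omega_\pi$. Every partition $\rho=\pi\cup\beta$ is allowed in (2). It has at most $D/30$ parts of size at least $D$, so for each $k$ it arises from at most $(D/30)^k/k!$ pairs $(\pi,\beta)$.

From $34a\le M\le4Dk$ we get $a^{9M/a}\le e^{0.36k}$ and $D/2\le e^{0.01k}$. The total coefficient of $[Q\otimes H^\rho:\gamma]$ is therefore at most $\sum_{k\ge1}(e/15)^k<1$.

By (2), the last sum in (1) is at most $[I\cap\mathcal P_0:\gamma]$. Steps 1 and 2 now give $(*)$. ∎

## 5. Proof of Proposition B

Write $V=L\oplus W$, where $L$ is spanned by the first two basis vectors $t,u$. Put

$$\delta=(\lambda_3,\lambda_4,\dots),\qquad Y=\frac{\lambda_2z}{a^3},\qquad s=\Big\lfloor\min\Big(\frac{\lambda_2}{16a},\frac a8\Big)\Big\rfloor.$$

**Step 1: independent covariants.**

Fix $1\le j\le a/8$. Let $n=9$ if $aj$ is odd, and $n=8$ otherwise. Fix general vectors $\eta_2,\dots,\eta_n\in L^*$.

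An *assignment* leaves one of $y_1,y_2,y_3$ free and sets each other $y_k$, $k\le n$, equal to some $\eta_l$. The *correct* assignment leaves $y_1$ free and sets $y_k=\eta_k$. There is a multihomogeneous polynomial $g_0$ in brackets of length two, of bounded degree, that vanishes identically on every assignment except the correct one. To construct it, take one factor for each wrong assignment.

- If $(y_4,\dots,y_n)$ is wrong, then either two entries coincide or some cross-ratio is wrong. This is because the $\eta_l$ are general and there are at least five entries. Use the corresponding bracket or cross-ratio equation.
- Otherwise $y_k=\eta_l$ for some $k\le3$ and $l\ne k$. Use the combination of $[y_ky_4][y_5y_6]$ and $[y_ky_5][y_4y_6]$ that vanishes there.

For $v\in W$, let $[y_1y_2y_3]_v$ be the determinant in the coordinates $t,u,v$. For $1\le i\le s$ put

$$g_{j,i}(v)=[y_1y_2y_3]_v^{\,j}\,\big([y_1y_4][y_5y_6]\big)^i\big([y_1y_5][y_4y_6]\big)^{s-i}\,g_0\,f_j.$$

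Here $f_j$ is a product of brackets, independent of $i$, that raises the degree in every vector to $a$. The missing degrees lie in $[a/2,a]$, and we use one of two choices.

- **(I)** All brackets in $f_j$ have length one.
- **(II)** All have length two, except for a single bracket of length one when $a$ is even and $j$ is odd.

Choice (II) is possible because a degree sequence with even sum and no term exceeding the sum of the others belongs to a loopless multigraph.

Multiplication $(S^aV)^{\otimes n}\to S^n(S^aV)$ turns $g_{j,i}$ into a $GL(W)$-equivariant map $\theta_{j,i}:S^jW\to S^n(S^aV)$. Its image is fixed by $u\mapsto u+ct$ and by the unipotent group $\operatorname{Hom}(W,L)$.

Put $X_j=S^{a-j}L\otimes S^jW\subset S^aV$. Then

$$\theta_{j,i}(v^j)=c_{j,i}\otimes v^j+(\text{a polynomial in }X_0,\dots,X_{j-1}),$$

with $c_{j,i}\in\operatorname{Sym}(X_0)\otimes S^{a-j}L$.

The value of $c_{j,i}$ at $\sum_l\eta_l^a\in X_0^*$ is a sum over assignments, and only the correct one contributes. For $i=1,\dots,s$, the resulting forms in $y_1$ are nonzero multiples of $[y_1\eta_4]^i[y_1\eta_5]^{s-i}$ times a common factor, so they are linearly independent.

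Thus $c_{j,1},\dots,c_{j,s}$ are linearly independent over the fraction field of $\operatorname{Sym}(X_0)$. By triangularity in $j$, the coordinates of all the $\theta_{j,i}$ are algebraically independent.

**Step 2: the lower bound.**

Let $N=4a$. There is a partition $\mathbf j=(j_1,\dots,j_N)$ of $z$ into positive parts such that:

- at most one part is odd;
- every part is at most $2z/N=z/(2a)$;
- each value occurs at most $32N^2/z=512a^2/z$ times.

To obtain it, repeat the sequence $2,4,\dots,2\lfloor z/(4N)\rfloor$ cyclically to length $N$. Add $2$ to the entries in rotation until the sum is $z$ or $z-1$. Then add $1$ to one entry if needed.

For each set of $N$ distinct pairs $(j_k,i_k)$, the product of the images of the $\theta_{j_k,i_k}$ is a copy of $\bigotimes_kS^{j_k}W$, and these copies are independent. Each supplies $K_{\delta\mathbf j}$ highest weight vectors for $GL(V)$. All have the same weight $\mu=(\mu_1,\mu_2,\delta)$ and the same degree, which is at most $36a$.

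If $\lambda_1-\lambda_2\ge36a^2$, use choice (I). Then $\mu_1-\mu_2\le\lambda_1-\lambda_2$ and

$$\mu_2\le z+N(2s+O(1))\le\lambda_2-2.$$

Otherwise $\lambda_2\ge41a^2\ge\mu_2+2$, and we use choice (II). Then $\mu_1-\mu_2\le1$. Equality holds only if $a$ is even and $z$ is odd, in which case $\lambda_1-\lambda_2$ is odd.

In both cases $\lambda-\mu$ is a two-row partition to which (F4) applies.

Since $\lambda_2\le ab/2\le az$, we have $z/a\ge\sqrt Y$. Hence $sz/a^2\ge\sqrt Y/32$. Using (F2) and $\binom sk\ge(s/k)^k$, for large $C_1$ we get

$$m_{b,a}(\lambda)\ge\Big(\frac{sz}{512a^2}\Big)^{4a}K_{\delta\mathbf j}\ge(2^{-56}Y^2)^aK_{\delta\mathbf j}.\tag{5}$$

**Step 3: the upper bound.**

Decompose $S^bV=\bigoplus t^{b-i-j}u^iS^jW$. The $(t,u)$-weight space $(\lambda_1,\lambda_2)$ of $S^a(S^bV)$ is then a sum over multisets of $a$ pairs $(i,j)$ with total $(\lambda_2,z)$. Each summand embeds in a tensor product of $a$ symmetric powers of $W$. By (F3), it contains $S_\delta W$ at most $K_{\delta\mathbf j}$ times.

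With $x=e^{-a/\lambda_2}$ and $y=e^{-a/z}$, the number of multisets is at most

$$Y^ax^{-\lambda_2}y^{-z}\prod_{i,j\ge0}\Big(1-\frac{x^iy^j}{Y}\Big)^{-1}\le Y^ae^{2a}\exp\frac{2}{Y(1-x)(1-y)}\le(e^{10}Y)^a.$$

So $m_{a,b}(\lambda)\le(e^{10}Y)^aK_{\delta\mathbf j}$. Comparison with (5) proves $(*)$ once $C_1\ge2^{56}e^{10}$. ∎

## 6. Proof of Proposition C

### 6.1 Separating permutations

Call $\alpha\in\mathbb N^N$ *balanced* if its entries differ by at most one. Write $\sigma y=(y_{\sigma(1)},\dots,y_{\sigma(N)})$. Say that $\mu$ *separates $N$ points* if, for balanced $\alpha$ of size $|\mu|$ and general $y$, the $N!$ functionals $g\mapsto g(\sigma y)$ on $R(\mu,\alpha)$ are linearly independent.

Independence is an open condition, so one $y$ suffices. By permuting variables, it is enough to find for this $y$, and for every balanced $\alpha$, some $g\in R(\mu,\alpha)$ with $g(\sigma y)\ne0$ exactly when $\sigma=1$.

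**Lemma 6.** If $\mu$ separates $N$ points and $\mu+\nu\vdash aN$, then

$$m_{N,a}(\mu+\nu)\ge\frac{d_N(\nu)}{N!\,(e(a+1))^N}.$$

*Proof.* Choose $g_1,\dots,g_{N!}\in R(\mu,\alpha)$ with $\det(g_i(\sigma y))\not\equiv0$, and put $\beta=(a^N)-\alpha$. The map

$$h\longmapsto\Big(\sum_\sigma g_i(\sigma y)h(\sigma y)\Big)_i$$

is injective on $R(\nu,\beta)$. By (F1), $K_{\nu\beta}\le N!\,m_{N,a}(\mu+\nu)$.

Since $\beta$ is balanced, (F3) shows that $K_{\nu\beta}$ is the largest weight multiplicity of $S_\nu\mathbb C^N$. There are at most $\binom{aN+N}{N}\le(e(a+1))^N$ weights. ∎

In Lemmas 7–9, $N$ is large, $3\le r\le N/56$, and all columns of $\mu$ have length in $[r,2r]$. The rank of a set of indices means the rank of the corresponding vectors. A configuration $y$ is *spread* if

$$|X|\le\frac N{8r}\operatorname{rk}X\quad\text{for all }X\subset[N]$$

and every bracket of linearly independent $y_i$ is nonzero. The last condition holds after a general change of coordinates.

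**Lemma 7.** Let $y$ be spread. Let $g$ be a multihomogeneous bracket polynomial using some columns of $\mu$, with $g(y)\ne0$. Let $I_1,\dots,I_h$ be independent sets of size at most $r$. Suppose that, for some $\Delta\ge1$:

1. if $g(\sigma y)\ne0$ and all $\sigma(I_k)$ are independent, then $\sigma=1$;
2. each index has degree at most $\Delta$ in $g$ and lies in at most $\Delta$ of the $I_k$;
3. $hr\le N\Delta$ and $|\mu|\ge12N\Delta$.

Then $\mu$ separates $N$ points.

*Proof.* Fix a balanced $\alpha$ and put $c=|\mu|/N$. Place each $I_k$ in its own unused column. These columns and those of $g$ have total size at most $3N\Delta$, so the empty columns have total size at least $cN/2$. To reach weight $\alpha$, index $i$ must be inserted $\beta_i$ more times, where $0\le\beta_i\le2c$.

A column not used by $g$, with length $\ell$ and present contents $I$, defines a matroid with rank function

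$$X\longmapsto\min(\ell,\operatorname{rk}(X\cup I))-|I|.$$

By the matroid partition theorem [EF], the insertions can be made with all columns independent provided that, for every $X$, the sum of these ranks is at least $\sum_{i\in X}\beta_i$.

If $\operatorname{rk}X\ge2r$, the sum of the ranks is the total number of vacancies, which is $\sum_i\beta_i$. Otherwise the empty columns alone contribute at least

$$\frac{\operatorname{rk}X}{2r}\cdot\frac{cN}{2}\ge2c|X|.$$

So the insertions can be made. The product of $g$ with the resulting brackets lies in $R(\mu,\alpha)$, and is nonzero at $\sigma y$ exactly when $\sigma=1$. ∎

**Lemma 8.** There is an absolute $C_2$ such that $\mu$ separates $N$ points if $|\mu|\ge C_2N(N/r)^2\log N$.

*Proof.* Subdivide the edges of the complete graph on four vertices into six paths of distinct lengths, all at least two. Choose the lengths so that the number of vertices plus edges is $N$ or $N-1$. This graph has no nontrivial automorphism.

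Take a basis vector $e_p$ for each vertex, $e_p+e_q$ for each edge, and one more basis vector if needed. The dependent triples are exactly the sets $\{e_p,e_q,e_p+e_q\}$, and the vertices are the elements lying in at least two of them. Hence only the identity sends all independent triples to independent triples.

The support of each vector meets that of at most six others, which we call its neighbours. So $\operatorname{rk}X\ge|X|/7$, and the configuration is spread in general coordinates.

Divide $[N]$ into $O(N/r)$ groups of size at most $r/3$. In a union of three groups, take a uniformly random subset and delete every element that lies in a circuit of that subset. What remains is independent and has size at most $r$.

An independent triple in the union survives if it is chosen and its at most 18 other neighbours are not. This has probability at least $2^{-21}$. So $O(\log N)$ such sets cover all independent triples in the union.

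Apply Lemma 7 to all these sets, with $g=1$ and $\Delta=O((N/r)^2\log N)$. ∎

**Lemma 9.** If $|\mu|\ge N^{1.85}$, then $\mu$ separates $N$ points.

*Proof.* Lemma 8 covers $r\ge N^{3/5}$. Otherwise put $s=\lceil rN^{1/5}\rceil$.

Choose general vectors $y_1,\dots,y_s$ and $s$ general two-dimensional subspaces $\Pi_j$, indexed modulo $s$. For $i>s$, choose $y_i$ general in $\Pi_i$. A set is independent exactly when it has at most two vectors in each plane. Each plane contains at most $N/s$ of the vectors, so $y$ is spread.

We impose three conditions on $\sigma$, of the kinds allowed in Lemma 7.

*(a) $\sigma$ preserves $[s]$.* The sets $F_1=[3s]$ and $F_2=[s]\cup\{3s+1,\dots,5s\}$ are independent. Divide each into $O(s/r)$ groups of size at most $r/3$, and let the $I_k$ be the unions of three groups within $F_1$ or within $F_2$. There are $O(N^{3/5})$ such sets, and each index lies in $O(N^{2/5})$ of them.

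If all $\sigma(I_k)$ are independent, each $\sigma(F_j)$ has at most two vectors in each plane. Having $3s$ elements, it must contain $[s]$. Since $F_1\cap F_2=[s]$, we get $\sigma([s])=[s]$.

*(b) $\sigma$ fixes $[s]$ pointwise.* Apply Lemma 8 to the general vectors $y_1,\dots,y_s$, using just enough columns of $\mu$. This gives a bracket polynomial, of degree $O(N^{2/5}\log N)$ in each vector, that is nonzero on the identity ordering and on no other.

*(c) $\sigma$ fixes each $i>s$ in turn.* Suppose all earlier indices are fixed. The $4r$ vectors preceding $y_i$ are independent. Given two columns of lengths $\ell,\ell'$, choose among these vectors disjoint sets $P,P'$ of sizes $\ell$ and $\ell'-1$. The products

$$[y_i,P\setminus p]\,[p,P']\qquad(p\in P)$$

have the same multidegree. As functions of the $i$th argument, they form a basis of the linear forms in the first $\ell$ coordinates. So two columns suffice to apply any prescribed linear form in the first $r$ coordinates to the $i$th argument.

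Choose such forms, all nonzero at $y_i$, so that each later vector is killed by one of them. Vectors in the plane of $y_i$ are killed one at a time. Other planes are killed $\lfloor(r-1)/2\rfloor\ge r/4$ at a time. This takes at most $N/s+4s/r+1$ forms, and their product is nonzero only if $\sigma(i)=i$.

Let $g$ be the product of all factors from (b) and (c). Its degree in each vector is at most

$$O(N^{2/5}\log N)+(4r+1)(N/s+4s/r+1)=O(N^{4/5}).$$

So it uses $O(N^{1.8})$ boxes, which $\mu$ can supply. Lemma 7 applies with $\Delta=O(N^{4/5})$. ∎

### 6.2 Counting

Call a column *long* if its length is at least three.

**Lemma 10.** Let $120a\le N\le a^{1.01}$. Let $\kappa\vdash aN$ have at most $a$ rows, and suppose its long columns have total size at least $a^{1.95}$. Then $m_{N,a}(\kappa)\ge d_a(\kappa)$.

If, in addition, its columns of length at least $r'$ have total size at least $aN/4$, then $m_{N,a}(\kappa)\ge e^{r'N/50}d_a(\kappa)$.

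*Proof.* For some $r=3\cdot2^i\le a$, the columns with length in $[r,2r)$ have total size at least $a^{1.94}$. Form $\mu$ from some of them, with $a^{1.87}\le|\mu|\le a^{1.88}$. By Lemma 9, $\mu$ separates $N$ points.

Put $\nu=\kappa-\mu$ and $G=\log(d_N(\nu)/d_a(\nu))$. By the hook-content formula, $e^G=\prod(N+c)/(a+c)$, taken over the contents $c$ of the boxes of $\nu$. So if $\nu$ has at least $q$ columns of length at least $p$, then

$$G\ge p\sum_{j=1}^{\lceil q\rceil}\log\frac{N+j}{a+j}=p\sum_{i=a+1}^N\log\frac{i+\lceil q\rceil}{i}\ge0.99\,pN\log(1+q/N).\tag{6}$$

We may take $p=r$ and $q=a^{1.93}/r$. Since $r\log(1+x/r)$ increases with $r$,

$$G\ge2.97\,N\log(1+a^{0.92}/3)\ge2.7\,N\log a.$$

The denominator in Lemma 6 is therefore at most $a^{2.02N}\le e^{3G/4}$.

Next, $\mu$ has at most $2r$ rows, each of length at most $q'=a^{-0.05}q$. Counting weakly increasing rows gives

$$\log d_a(\mu)\le2r\min\big(q'\log a,\ a+a\log(1+q'/a)\big).$$

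If $q\le N$, the first bound is $o(rq)$, while (6) gives $G\ge rq/2$. If $q\ge N$, then $q'/a\le q/N$, and the second bound is at most $5ra\log(1+q/N)$. As $N\ge120a$, in both cases $\log d_a(\mu)\le G/20$.

Lemma 6 now gives

$$m_{N,a}(\kappa)\ge e^{G/4}d_a(\nu)\ge e^{G/5}d_a(\mu)d_a(\nu)\ge e^{G/5}d_a(\kappa).$$

Under the additional hypothesis, $\nu$ has at least $N/8$ columns of length at least $r'$. Then (6) gives $G\ge r'N/10$. ∎

*Proof of Proposition C.* The long columns of $\lambda$ have total size at least $z\ge a^{1.95}$. By (F1), it suffices to show that $m_{b,a}(\lambda)\ge d_a(\lambda)$. If $b\le a^{1.01}$, this is Lemma 10.

Otherwise put $n=\lceil a\log^2a\rceil$. Set aside the longest columns of $\lambda$ until their total size first reaches $an$.

Among any $a$ columns, some nonempty subset has total size divisible by $a$. So, while the remaining long columns have total size at least $an+a^2$, we can remove a group of them whose size is divisible by $a$ and lies in $[an,an+a^2]$. Do this repeatedly. From the other columns not set aside, remove groups of $4a$ columns of length two and groups of $8a$ columns of length one, for as long as possible.

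The columns left over, together with those set aside, form a partition $\kappa\vdash aN$ with $n\le N\le4n$. Its long columns have total size at least $a^{1.95}$. Every removed group occurs in $\operatorname{Sym}(S^aV)$, by Lemma 10 or (F4). Thus $m_{b,a}(\lambda)\ge m_{N,a}(\kappa)$ by (F2).

Let $r'$ be the number of rows of $\lambda-\kappa$. The columns set aside have length at least $r'$ and total size at least $aN/4$. Also

$$d_a(\lambda-\kappa)\le(ab+1)^{ar'}\le e^{r'N/50}.$$

Lemma 10 gives $m_{N,a}(\kappa)\ge d_a(\kappa)\,d_a(\lambda-\kappa)\ge d_a(\lambda)$. ∎

This completes the proofs of Theorems 1 and 2.

## References

[A] M. Aprodu, G. Farkas, Ş. Papadima, C. Raicu, J. Weyman, *Koszul modules and Green's conjecture*, Invent. Math. 218 (2019); arXiv:1810.11635.

[B1] M. Brion, *Stable properties of plethysm: on two conjectures of Foulkes*, Manuscripta Math. 80 (1993), 347–371.

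[B2] M. Brion, *Sur certains modules gradués associés aux produits symétriques*, Sémin. Congr. 2, Soc. Math. France, 1997.

[BIP] P. Bürgisser, C. Ikenmeyer, G. Panova, *No occurrence obstructions in geometric complexity theory*, J. Amer. Math. Soc. 32 (2019).

[BP] C. Bowman, R. Paget, *The partition algebra and the plethysm coefficients I: stability and Foulkes' conjecture*, arXiv:1809.08128.

[CIM] M.-W. Cheung, C. Ikenmeyer, S. Mkrtchyan, *Symmetrizing tableaux and the 5th case of the Foulkes conjecture*, arXiv:1509.03944.

[DS] S. Dent, J. Siemons, *On a conjecture of Foulkes*, J. Algebra 226 (2000), 236–249.

[EF] J. Edmonds, D. R. Fulkerson, *Transversals and matroid partition*, J. Res. Nat. Bur. Standards 69B (1965), 147–153.

[F] H. O. Foulkes, *Concomitants of the quintic and sextic up to degree four in the coefficients of the ground form*, J. London Math. Soc. 25 (1950), 205–209.

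[M] T. McKay, *On plethysm conjectures of Stanley and Foulkes*, J. Algebra 319 (2008), 2050–2071.

[MN] J. Müller, M. Neunhöffer, *Some computations regarding Foulkes' conjecture*, Experiment. Math. 14 (2005), 277–283.

[O] OpenAI, preprints on quadratic stabilization of the Foulkes–Howe map and on the sixth case of Foulkes' conjecture, 2026 (cited from memory).

[PP] I. Pak, G. Panova, *Strict unimodality of q-binomial coefficients*, C. R. Math. Acad. Sci. Paris 351 (2013), 415–418, and corrigendum.

[PW] R. Paget, M. Wildon, *Set families and Foulkes modules*, J. Algebraic Combin. 34 (2011), 525–544.

[S] S. Sarkar, *Stability of plethysm coefficients and modified polynomial induction*, arXiv:2610.07929.

[T] R. M. Thrall, *On symmetrized Kronecker powers and the structure of the free Lie ring*, Amer. J. Math. 64 (1942), 371–388.
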